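\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newenvironment{remark}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\def\Hom{\mathop{\rm Hom}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{{\rm P}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\QQ}{\mathcal{Q}}

\begin{document}

\title{Integrable geodesic flows from real curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a compact semisimple Lie group $G$ and a bordered Riemann surface whose double $X$ has genus $g\ge 2$ we associate real analytic Riemannian metrics on $G^g$ whose geodesic flows are completely integrable, with integrals polynomial in the momenta. For $G=SU(2)$ the integrals are quadratic and define a family of quadrics in each cotangent space. We show that for a generic such metric they generate all Killing tensors, even locally, so that there are no Killing fields and no separation of variables. The quadrics of rank three determine $X$ up to a finite ambiguity.
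\end{abstract}

\section{Introduction}

Jacobi integrated the geodesic flow of the ellipsoid by means of an integral quadratic in the momenta. Closed Riemannian manifolds with a complete set of commuting polynomial integrals are still hard to find, and the construction of new ones is a standing problem of the subject (see the surveys \cite{BJ}, \cite{BMMT}, \cite{BM}). In higher dimensions the principal sources have been separation of variables and the geometry of Lie groups. The second of these gives the left-invariant metrics of Manakov \cite{Man} and Mishchenko and Fomenko \cite{MF}, and metrics on homogeneous spaces and biquotients \cite{Th}, \cite{BJ}. In the higher-dimensional examples known to us, a spectral parameter, if there is one, lies on a rational or elliptic curve.

Curves of higher genus carry the Hitchin system \cite{H1} and its meromorphic versions \cite{Bot}, \cite{Mar}. This lives on a cotangent bundle and its Hamiltonians are polynomial in the momenta, some of them quadratic. However, it is holomorphic, and to obtain a Riemannian metric one needs a smooth compact real form on which one of the quadratic Hamiltonians is everywhere positive definite. The question we address is whether this can be arranged in every genus, and whether the resulting metrics are really new.

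The answer to both parts is yes. Let $G$ be a compact connected semisimple group and $X$ the double, of genus $g\ge 2$, of a bordered Riemann surface. In Section \ref{cot} we identify the cotangent spaces of $G^g$ with spaces of Higgs fields on $X$ which take values in the compact Lie algebra at the real points. The squared length of the Higgs field at a real point is then a nonnegative quadratic Hamiltonian, and a sum of $2g$ of these is a metric. In Section \ref{int} we prove that its geodesic flow is completely integrable (Theorem \ref{main}).

In Section \ref{spheres} we take $G=SU(2)$. We then have $3g$ commuting quadratic integrals on $(S^3)^g$, and for a generic metric in their span we determine all polynomial integrals: they are just the polynomials in these $3g$, and the same is true on any connected open set (Theorem \ref{killing}). It follows that the metric has no local Killing field and that its Hamilton--Jacobi equation does not separate in any local coordinates. So it comes from neither of the two sources above. Moreover any open piece of the metric determines the curve $X$ up to finitely many possibilities (Corollary \ref{torelli}).

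Several of the ingredients are known. The use of Schottky groups and Poincar\'e series to describe Higgs fields goes back to Bernard \cite{Ber} and Enriquez and Rubtsov \cite{ER}. The complex integrable system is that of \cite{H1}, \cite{Bot}, \cite{Mar}, although we give a direct proof of what we need. Real forms of the Hitchin system are studied in \cite{BS}, those with a compact structure group along the real points appear in \cite{GW} and \cite{EFK}, and quadratic Hitchin Hamiltonians are used in \cite{CY} to define metrics for sigma models. To distinguish the metrics we use an idea from \cite{H2}, where the singular members of the family of quadrics on a cotangent space serve as an invariant, and where it is noted that the points of the curve give quadrics of rank at most three.

The problem of finding new integrable metrics is open-ended and we do not claim to close it. In particular we say nothing about surfaces, and for groups of higher rank we do not prove that the integrals of higher degree are irreducible.

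\section{The cotangent bundle}\label{cot}

Take $2g$ disjoint closed discs $\Delta_1,\Delta_1',\dots,\Delta_g,\Delta_g'$ in $\C$, centred on the real axis, and $\gamma_j\in PSL(2,\R)$ mapping the exterior of $\Delta_j$ onto the interior of $\Delta_j'$. The $\gamma_j$ freely generate a Schottky group $\Gamma$. Its domain of discontinuity $\Omega\subset\PP^1$ has the complement $D$ of the discs as a fundamental domain, and $X=\Omega/\Gamma$ is a compact Riemann surface of genus $g$. It is the double of the quotient of the upper half plane by $\Gamma$, and the curves which arise in this way depend on $3g-3$ real moduli. Let $x_0\in X$ be the image of $\infty$, let $K$ be the canonical bundle and put $L=K(x_0)$.

We shall use the classical fact that
\begin{equation}\label{conv}
\sum_{\gamma\in\Gamma} d(\gamma a,\gamma b)<\infty
\end{equation}
locally uniformly for $a,b\in\Omega$, where $d$ is the chordal distance. Indeed the spherical derivatives of $\gamma$ at the points of a compact subset of $\Omega$ are comparable, uniformly in $\gamma$, and they are summable because the translates of a short real arc in $D$ are disjoint.

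Fix an invariant positive definite inner product $\langle\,,\rangle$ on the Lie algebra $\lie$ of $G$, and extend it bilinearly to the complexification $\lie^c$. Our manifold is
$$M=\Hom(\Gamma,G)\cong G^g .$$
For $\rho\in M$ we put $\rho_j=\rho(\gamma_j)$, and we write the adjoint action as multiplication. Each $\rho$ defines a flat unitary bundle $\lie_\rho$ on $X$ with fibre $\lie^c$, isomorphic to its dual. A holomorphic section of a flat unitary bundle is parallel, and every line bundle of degree zero is flat unitary. Hence
\begin{equation}\label{van}
H^0(X,\lie_\rho\otimes N)=0\quad\mbox{for every line bundle $N$ of negative degree.}
\end{equation}
By Serre duality and Riemann--Roch the space of Higgs fields
$$V^c_\rho=H^0(X,\lie_\rho\otimes L)$$
therefore has dimension $g\dim G$ for every $\rho\in M$, reducible or not.

An element of $V_\rho^c$ is a $\lie^c$-valued meromorphic form $\Phi=\varphi(z)dz$ on $\Omega$, with at most simple poles on the orbit of $\infty$, such that $\gamma^*\Phi=\rho(\gamma)\Phi$. Those which satisfy $\varphi(\bar z)=\overline{\varphi(z)}$ form a real subspace $V_\rho$ whose complexification is $V_\rho^c$. Orient all circles anticlockwise and define the periods
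$$p_j=\frac{1}{2\pi i}\int_{\partial\Delta_j'}\Phi .$$
They lie in $\lie$ if $\Phi\in V_\rho$. The period around $\partial\Delta_j$ is $-\rho_j^{-1}p_j$, so at infinity
$$\varphi(z)=\frac{\mu}{z}+O(z^{-2}),\qquad \mu=\sum_j(p_j-\rho_j^{-1}p_j).$$
Thus $\mu$ is the value of the section $\Phi$ at $x_0$.

\begin{prp}\label{periods}
For every $\rho\in M$ the periods define an isomorphism $V_\rho\cong\lie^g$.
\end{prp}
\begin{proof}
The dimensions agree, so suppose that $\Phi\in V_\rho$ has all $p_j=0$. Then $\mu=0$, so $\Phi$ is holomorphic. Its periods vanish on all translates of the boundary circles, and these generate the first homology of $\Omega$. Hence $F(z)=\int_\infty^z\Phi$ is single-valued. It satisfies
$$F(\bar z)=\overline{F(z)},\qquad F(\gamma z)=\rho(\gamma)F(z)+F(\gamma\infty),$$
and $F(\gamma\infty)\in\lie$ because $\gamma\infty$ is real. The imaginary part $u$ of $F$ is therefore a harmonic $\lie$-valued function with $u(\gamma z)=\rho(\gamma)u(z)$. Then $\langle u,u\rangle$ is a subharmonic function on $X$, hence constant, and it vanishes at $x_0$. So $u=0$, $F$ is constant and $\Phi=0$.
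\end{proof}

We describe a tangent vector to $M$ by $a_j=\dot\rho_j\rho_j^{-1}\in\lie$, and use the pairing $\sum\langle p_j,a_j\rangle$ to identify $T^*_\rho M$ with $V_\rho$. The canonical symplectic form on $T^*M$ is then
\begin{equation}\label{omega}
\omega(v,v')=\sum_j\big(\langle\dot p_j,a_j'\rangle-\langle\dot p_j',a_j\rangle+\langle p_j,[a_j,a_j']\rangle\big),
\end{equation}
and $\mu$ is the moment map for the action of $G$ by conjugation.

The bundles $\lie_\rho$ form a holomorphic family over $\Hom(\Gamma,G^c)$. Both the vanishing of $H^1(X,\lie_\rho\otimes L)$ and the bijectivity of the period map are open conditions. So over a neighbourhood of $M$ the spaces $V^c_\rho$ form a holomorphic vector bundle, which the periods identify with the holomorphic cotangent bundle. In particular, for finite $w\in D$ the value $\varphi(w)$ is a real analytic function on $T^*M$, linear in the momenta. The calculations of the next section take place in this holomorphic cotangent bundle, at points $(\rho,\Phi)$ with $\rho\in M$ and $\Phi\in V_\rho^c$.

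Finally, call $\rho\in M$ {\it good} if it leaves no line in $\lie^c$ invariant. This is an open condition. It holds when the image of $\rho$ is dense, and such $\rho$ exist since $g\ge2$ \cite{Kur}. If $\rho$ is good then $\lie_\rho(x-x_0)$ has no parallel section, and hence no holomorphic one, for any $x\in X$. By duality $H^1(X,\lie_\rho\otimes L(-x))=0$, so that $\lie_\rho\otimes L$ is generated by its sections.

\section{The integrable system}\label{int}
\subsection{The Lax equation}

Differentiating the condition $\gamma_j^*\Phi=\rho_j\Phi$, a tangent vector at $(\rho,\Phi)$ gives a pair $v=(a,\dot\Phi)$, where $\dot\Phi$ has at most simple poles on the orbit of $\infty$ and
\begin{equation}\label{tangent}
\gamma_j^*\dot\Phi=\rho_j\dot\Phi+[a_j,\gamma_j^*\Phi].
\end{equation}
The pair determines the vector, and the space of such pairs has dimension at most $2g\dim G$, so every pair occurs.

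For finite $w\in D$ and $\xi\in\lie^c$ the series
$$R_{w,\xi}(z)=\sum_{\gamma\in\Gamma}\rho(\gamma)^{-1}\xi\left(\frac1{w-\gamma z}-\frac1{w-\gamma\infty}\right)$$
converges by (\ref{conv}), since $\rho$ is unitary. It vanishes at $\infty$, and its only pole in $D$ is at $w$, with principal part $\xi/(w-z)$. Reindexing the sum gives
$R_{w,\xi}(\gamma z)=\rho(\gamma)R_{w,\xi}(z)+R_{w,\xi}(\gamma\infty)$.

Now take $\eta\in\lie^c$, finitely many finite points $w_k\in D$, and elements $\xi_k$ which commute with $\varphi(w_k)$. Put
\begin{equation}\label{R}
R=\eta+\sum_kR_{w_k,\xi_k}.
\end{equation}
Then $\gamma_j^*R=\rho_jR+c_j$ for constants $c_j\in\lie^c$. The form $[R,\Phi]$ is regular at the $w_k$ and satisfies (\ref{tangent}) with $a_j=c_j$, so $v_R=(c,[R,\Phi])$ is a tangent vector.

\begin{prp}\label{lax}
For every tangent vector $v=(a,\dot\Phi)$,
$$\omega(v,v_R)=\langle\eta,\dot\mu\rangle+\sum_k\langle\xi_k,\dot\varphi(w_k)\rangle .$$
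\end{prp}
\begin{proof}
The right hand side is minus the sum of the residues in $D$ of the form $\alpha=\langle R,\dot\Phi\rangle$. It is therefore $1/2\pi i$ times the sum of the integrals of $\alpha$ over the $2g$ circles. By invariance of the inner product
$$\alpha=\gamma_j^*\langle R-c_j,\dot\Phi-[a_j,\Phi]\rangle,$$
and $\gamma_j$ maps $\partial\Delta_j$ to $\partial\Delta_j'$ reversing the orientation. These two circles thus contribute
$$\frac1{2\pi i}\int_{\partial\Delta_j'}\langle c_j,\dot\Phi\rangle+\langle R,[a_j,\Phi]\rangle-\langle c_j,[a_j,\Phi]\rangle
=\langle\dot p_j,c_j\rangle-\langle \dot p_j',a_j\rangle+\langle p_j,[a_j,c_j]\rangle,$$
where $\dot p_j'$ is the period of $[R,\Phi]$. Summing over $j$ gives (\ref{omega}).
\end{proof}

Let $P$ be an invariant polynomial on $\lie$. Its gradient $\xi=\nabla P(\varphi(w))$ commutes with $\varphi(w)$, and the proposition says that the Hamiltonian vector field of $P(\varphi(w))$ is $v_R$ for $R=R_{w,\xi}$. Along this vector field $\dot\Phi=[R,\Phi]$ and $R(\infty)=0$, so it annihilates $\mu$ and every invariant polynomial in $\Phi$. Hence {\it the functions $P(\varphi(w))$ Poisson commute with one another and with all functions of $\mu$.} In the same way the Hamiltonian vector field of $f(\mu)$ is given by the constant $R=\nabla f(\mu)$, and two such functions commute if they do so for the Lie--Poisson bracket on $\lie$.

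\subsection{Independence}

Let $G$ have rank $\ell$ and let $P_1,\dots,P_\ell$ be homogeneous generators of the invariant polynomials, of degrees $d_i\ge2$. The line bundle $L^{d_i}$ has $m_i=(2g-1)d_i-(g-1)$ independent sections and no $H^1$. Since $D$ contains infinitely many real points, we can choose real points $w_{ik}\in D$, $1\le k\le m_i$, all finite and distinct, such that no nonzero section of $L^{d_i}$ vanishes on the corresponding divisor $D_i$. The Euler characteristic of $L^{d_i}(-D_i)$ is zero, so by duality
\begin{equation}\label{dual}
H^0(X,K\otimes L^{-d_i}(D_i))=0.
\end{equation}

Put $s=(\dim G-\ell)/2$. By the theorem of Mishchenko and Fomenko \cite{MF} there are commuting homogeneous polynomials $f_1,\dots,f_s$ on $\lie$ which are independent on a generic adjoint orbit. In other words, the vectors $[\nabla f_b(\mu),\mu]$ are linearly independent for generic $\mu$. Since $\sum(2d_i-1)=\dim G$, the commuting functions
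\begin{equation}\label{list}
P_i(\varphi(w_{ik})),\qquad f_b(\mu)
\end{equation}
number $\sum m_i+s=g\dim G=\dim M$. They are real on $T^*M$ and polynomial in the momenta.

An element of $\lie^c$ is {\it regular} if its centralizer has dimension $\ell$. We need two standard facts (see \cite{Kos}). At a regular element the gradients $\nabla P_i$ form a basis of the centralizer, and the elements which are not regular form a subvariety of codimension three.

\begin{prp}\label{indep}
Let $\rho\in M$ and $\Phi\in V^c_\rho$. Suppose that $\Phi$, as a section of $\lie_\rho\otimes L$, is regular at every point of $X$, and that the vectors $[\nabla f_b(\mu),\mu]$ are linearly independent. Then the differentials of the functions (\ref{list}) are linearly independent at $(\rho,\Phi)$.
\end{prp}
\begin{proof}
Suppose that the combination with coefficients $\lambda_{ik},\nu_b$ vanishes. Form $R$ as in (\ref{R}), with $\xi_{ik}=\lambda_{ik}\nabla P_i(\varphi(w_{ik}))$ and $\eta=\sum\nu_b\nabla f_b(\mu)$. By Proposition \ref{lax} we have $v_R=0$, that is, all $c_j=0$ and $[R,\Phi]=0$. The residue at infinity gives $[\eta,\mu]=0$, so all $\nu_b=0$ and $\eta=0$.

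Thus $R$ is a meromorphic section of $\lie_\rho$ which commutes with $\Phi$ and vanishes at $x_0$. Now $\nabla P_i(\Phi)$ is a holomorphic section of $\lie_\rho\otimes L^{d_i-1}$, and at every point these give a basis of the centralizer of $\Phi$. So $R=\sum R_i\nabla P_i(\Phi)$, where $R_i$ is a meromorphic section of $L^{1-d_i}$ which vanishes at $x_0$ and has at most simple poles on $D_i$. Since $L(-x_0)=K$, (\ref{dual}) gives $R_i=0$. Hence $R$ has no poles and all $\lambda_{ik}=0$.
\end{proof}

If $\rho$ is good, evaluation of $V^c_\rho$ at each point of $X$ is surjective. The pairs $(\Phi,x)$ for which $\Phi(x)$ is not regular then have codimension three in $V^c_\rho\times X$. So {\it for good $\rho$ the Higgs fields which fail to be everywhere regular form a subvariety of codimension at least two in $V^c_\rho$.}

\subsection{The metric}

For a finite real point $w\in D$ consider the quadratic Hamiltonian
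$$Q_w=\langle\varphi(w),\varphi(w)\rangle.$$
On $V_\rho$ we have $\varphi(w)\in\lie$, so $Q_w$ is nonnegative and vanishes precisely when $\varphi(w)=0$.

\begin{thm}\label{main}
Let $w_1,\dots,w_m$ be distinct finite real points of $D$, with $m\ge2g$, and let $t_k>0$. Then $H=\sum t_kQ_{w_k}$ is the Hamiltonian of a real analytic Riemannian metric on $G^g$. Its geodesic flow has $g\dim G$ commuting analytic integrals, polynomial in the momenta, which are independent on a dense open subset of the cotangent bundle.
\end{thm}
\begin{proof}
If $H$ vanishes at $\Phi\in V_\rho$ then $\Phi$ is a section of $\lie_\rho\otimes L(-w_1-\dots-w_m)$. As $\deg L=2g-1$, it is zero by (\ref{van}). So $H$ is positive definite on every cotangent space.

The functions (\ref{list}) commute with each other and with $H$. For good $\rho$ the map $\mu:V_\rho^c\to\lie^c$ is surjective, so the hypotheses of Proposition \ref{indep} hold on a nonempty Zariski open subset of $V^c_\rho$. This subset meets the real form $V_\rho$. The functions are therefore independent at one point of the connected manifold $T^*M$, and by analyticity on a dense open set.
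\end{proof}

\begin{remark}
The metric is quite explicit. With the convention $1/(z-\infty)=0$, the Higgs field with periods $p_j$ is
$$\varphi(z)=\sum_{j=1}^g\sum_{\gamma\in\Gamma}\rho(\gamma)p_j\left(\frac1{z-\gamma\gamma_j\infty}-\frac1{z-\gamma\infty}\right).$$
The series converges by (\ref{conv}) and is equivariant, and $\partial\Delta_j'$ separates the two poles of just one term, that with index $j$ and $\gamma=1$. The pole at $x_0$ is what gives a manifold: holomorphic Higgs fields have $\mu=0$ and correspond to the singular quotient of $G^g$ by conjugation.
\end{remark}

\section{Products of three-spheres}\label{spheres}
\subsection{The family of quadrics}

Now let $G=SU(2)$, so that $M=(S^3)^g$ has dimension $n=3g$ and $\lie\cong\R^3$. There is one invariant polynomial, and it gives the quadratic map
$$q:V^c_\rho\rightarrow H^0(X,L^2),\qquad q(\Phi)=\langle\Phi,\Phi\rangle.$$
The functions $Q_w$ span a real vector space $\QQ_0$ of dimension $3g-1$, whose complexification is $H^0(X,L^2)^*$. It contains $\langle\mu,\mu\rangle$, the value of $q$ at $x_0$. For the remaining integral we take the Euler top
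$$T=\langle A\mu,\mu\rangle,$$
where $A$ is a real symmetric matrix with distinct eigenvalues. Put $\QQ=\QQ_0\oplus\R T$ and let $Q_1,\dots,Q_n$ be a basis. By Theorem \ref{main} the members of $\QQ$ which are positive definite at all points of $M$ form a nonempty open cone $\QQ^+$, and each of them is a metric with integrable geodesic flow.

Every nonzero element of $\lie^c$ is regular, and $[A\mu,\mu]=0$ only on the three eigenlines of $A$, which have codimension two. Proposition \ref{indep} thus shows that, for good $\rho$, the differentials $dQ_i$ are independent outside a subvariety of codimension at least two in $V^c_\rho$.

\begin{prp}\label{poly}
Let $U\subset M$ be a connected open set of good representations. Let $f$ be an analytic function on $T^*U$ which is a homogeneous polynomial in the momenta. If $df\wedge dQ_1\wedge\dots\wedge dQ_n=0$, then $f$ is a polynomial in $Q_1,\dots,Q_n$ with constant coefficients.
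\end{prp}
\begin{proof}
We use induction on the degree $e$ of $f$. The hypothesis is polynomial in the momenta, so it holds for complex momenta too. Where the $dQ_i$ are independent we can write uniquely
$$df=\sum b_i\,dQ_i .$$
For fixed $\rho$, Cramer's rule shows that $b_i$ is a regular function on the complement of a subvariety of codimension at least two in $V^c_\rho$. It is therefore a polynomial, and by scaling it is homogeneous of degree $e-2$. Its coefficients are analytic in $\rho$, since locally they are determined by its values at finitely many fixed momenta at which the $dQ_i$ are independent.

If $e\le1$ then all $b_i=0$ and $f$ is constant. If $e\ge2$, take the exterior product of the identity $\sum db_i\wedge dQ_i=0$ with all but one of the $dQ_j$. This shows that each $b_i$ satisfies the hypothesis, and so is a polynomial in the $Q_j$. Euler's identity $ef=2\sum b_iQ_i$ completes the proof.
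\end{proof}

\subsection{Killing tensors}

An integral of a geodesic flow which is a homogeneous polynomial in the momenta is the same thing as a Killing tensor, and the homogeneous parts of any polynomial integral are integrals. Killing tensors of a given degree correspond to the parallel sections of a linear connection built from the metric and its derivatives (see e.g.\ \cite{GL}). For an analytic metric they are therefore analytic and can be continued along any path. Since our $M$ is simply connected, a Killing tensor on a connected open subset extends to the whole of $M$.

\begin{thm}\label{killing}
Let $H\in\QQ^+$ lie outside a certain countable union of hyperplanes. Then, over any nonempty connected open subset of $(S^3)^g$, the algebra of polynomial integrals of the geodesic flow of $H$ is the polynomial ring $\R[Q_1,\dots,Q_{3g}]$.
\end{thm}
\begin{proof}
The map $(Q_1,\dots,Q_n):T^*M\to\R^n$ is proper because $\QQ^+$ is nonempty. Its image has interior points, so by Sard's theorem it has a nonempty regular fibre. A component of this fibre is a Liouville torus. Near it we have analytic action variables $I=(I_1,\dots,I_n)$, taking the value $I^0$ on the torus, and the matrix $\partial Q_i/\partial I_j$ is invertible.

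For each nonzero $k\in\mathbf{Z}^n$ the equation $\sum k_j\,\partial H/\partial I_j(I^0)=0$ thus defines a hyperplane in $\QQ$. Suppose that $H$ lies on none of these. Then none of the analytic functions $\sum k_j\,\partial H/\partial I_j$ vanishes identically, and by Baire's theorem the frequencies of $H$ are rationally independent for a dense set of $I$ near $I^0$. On the corresponding tori the orbits are dense. Every continuous integral $f$ is therefore constant on all nearby tori.

Now let $f$ be a Killing tensor, which we may take to be defined on all of $M$. We have shown that $df\wedge dQ_1\wedge\dots\wedge dQ_n$ vanishes on an open set, and so it vanishes everywhere. By Proposition \ref{poly}, $f$ is a polynomial in the $Q_i$ over an open subset of $M$, and hence over $M$. Finally the $Q_i$ are algebraically independent, since their differentials are independent at a point.
\end{proof}

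We call a metric as in the theorem {\it generic}.

\begin{corollary}
A generic metric has no nonzero Killing vector field on any open set, and its Hamilton--Jacobi equation is not additively separable in any system of local coordinates.
\end{corollary}
\begin{proof}
The first statement holds because $\R[Q_1,\dots,Q_n]$ has no elements of degree one. For a positive definite metric without local Killing fields, separable coordinates are necessarily orthogonal, and there are then $n$ linearly independent quadratic integrals which are all diagonal in these coordinates \cite{KM}, \cite{Ben}. By the theorem they would span $\QQ$. At a point $\rho$ of the chart the forms $Q_w$ would then be simultaneously diagonal, and so would have only finitely many different kernels.

The kernel of $Q_w$ is $\{\Phi\in V_\rho:\varphi(w)=0\}$, which is nonzero since $3g>3$. If infinitely many $w$ had the same kernel, a nonzero section of $\lie_\rho\otimes L$ would have infinitely many zeros, which is impossible.
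\end{proof}

\subsection{Quadrics of rank three}

For a generic metric, $\QQ$ is the space of all quadratic Killing tensors. So the subvariety
$$Z_\rho=\{[Q]\in\PP(\QQ\otimes\C): Q\mbox{ has rank at most $3$ on }V^c_\rho\}$$
is an invariant of the germ of the metric at $\rho$. The line bundle $L^2$ has degree $4g-2\ge2g+1$ and embeds $X$ in $\PP(\QQ_0\otimes\C)$. The image of $x\in X$ is the form $Q_x=\langle\Phi(x),\Phi(x)\rangle$, which has rank at most three, just as for the bicanonical curve in \cite{H2}. Thus $X\subset Z_\rho$.

\begin{prp}\label{comp}
For $\rho$ in a dense open subset of $M$, the curve $X$ is an irreducible component of $Z_\rho$.
\end{prp}
\begin{proof}
Let $\rho$ be good. Then $Q_x$ has rank exactly three, and its kernel is the space $W_x=H^0(X,\lie_\rho\otimes L(-x))$, of dimension $3g-3$. The tangent space at $Q_x$ to the cone over $Z_\rho$ lies in the kernel of the restriction map
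\begin{equation}\label{res}
\QQ\otimes\C\rightarrow S^2W_x^*.
\end{equation}
If this map has rank at least $3g-2$ for some $x$, then $Z_\rho$ has dimension one at $x$, and $X$ is a component.

A representation which is not good preserves an axis in $\R^3$. Such representations form a closed semialgebraic set of dimension at most $g+2\le3g-2$, so the good ones form a connected dense open set. Over this set, for fixed $x$, (\ref{res}) is an analytic map of vector bundles. It is therefore enough to find a single pair $(\rho,x)$, with $\rho$ good, for which the rank is at least $3g-2$.

We begin with $\QQ_0$. A good $\rho$ is irreducible and defines a stable rank two bundle $E_\rho$ with $\End_0E_\rho=\lie_\rho$ \cite{NS}. The Kodaira--Spencer map of the family $E_\rho$ is, up to a constant, dual to the period map on $W_{x_0}=H^0(X,\lie_\rho\otimes K)$, so it is surjective by Proposition \ref{periods}. A neighbourhood of $\rho$ in $\Hom(\Gamma,SL(2,\C))$ thus maps onto an open subset of the moduli space of stable bundles with trivial determinant. By Laumon's theorem \cite{Lau}, the bundles with no nonzero nilpotent holomorphic Higgs field form a dense Zariski open subset of this space. An open subset of the real form $M$ cannot lie in a proper complex analytic subset, so we may choose a good $\rho\in M$ for which $E_\rho$ has this property.

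The map $q:W_{x_0}\to H^0(X,K^2)$ is then a homogeneous map between spaces of dimension $3g-3$ which vanishes only at the origin. It is finite, and so its derivative is invertible somewhere. The same holds for
$$q:W_x\rightarrow H^0(X,L^2(-2x))$$
when $x$ is near $x_0$. For such $x$ the image $\mathcal S$ of $\QQ_0\otimes\C$ under (\ref{res}) has a basis of $3g-3$ algebraically independent quadratic forms. Consequently any linearly independent elements of $\mathcal S$ are algebraically independent.

Next we show that the linear map $\mu$ has rank at least two on $W_x$ for all but finitely many $x$. By (\ref{van}) a line subbundle of $\lie_\rho\otimes K$ has degree at most $2g-2$, and hence at most $g<3g-3$ independent sections. So the sections in $W_{x_0}$ do not all lie in a line subbundle, and for all but finitely many $x$ the intersection $W_x\cap W_{x_0}$ has codimension at least two in $W_{x_0}$. It has the same codimension in $W_x$, where it is the kernel of $\mu$. Fix such an $x$ near $x_0$.

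It remains to arrange that $T$ does not restrict to an element of $\mathcal S$. Conjugating $\rho$ and $\Phi$ by an element of $SU(2)$ preserves $q$ and rotates $\mu$. If $T$ restricted into $\mathcal S$ for every conjugate of $\rho$, then for $\rho$ itself $\mathcal S$ would contain the restriction of $\langle k^{-1}Ak\mu,\mu\rangle$ for all $k\in SO(3)$. It also contains that of $\langle\mu,\mu\rangle$. The trace-free symmetric matrices form an irreducible representation and $A$ is not scalar, so $\mathcal S$ would contain every quadratic form in $\mu$. In particular it would contain $u^2,uv,v^2$, where $u,v$ are two components of $\mu$ which are independent on $W_x$. These three forms are linearly independent but algebraically dependent, a contradiction. For some conjugate of $\rho$, therefore, (\ref{res}) has rank $3g-2$.
\end{proof}

\begin{corollary}\label{torelli}
Let $U$ be a nonempty open subset of $(S^3)^g$ with a generic metric. Up to isomorphism there are only finitely many curves $X$ which give rise to a generic metric containing an open set isometric to $U$.
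\end{corollary}
\begin{proof}
We may assume that $U$ is connected. By Theorem \ref{killing} an isometry identifies the spaces $\QQ$, and hence the varieties $Z_\rho$ at corresponding points. So by Proposition \ref{comp} each of the curves in question is isomorphic to a component of $Z_\rho$ for $\rho$ in a dense open subset of $U$. If there were infinitely many, Baire's theorem would give a point $\rho$ at which the projective variety $Z_\rho$ had infinitely many components.
\end{proof}

The $3g-3$ moduli of the real curve are thus moduli of the local Riemannian geometry. They are seen already in the linear equivalence class of the family of quadrics on a single cotangent space, so they cannot be absorbed by choosing a different Hamiltonian in the same integrable system.

\end{document}
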